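\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cO{\mathcal O}\def\cS{\mathcal S}
\def\fM{\mathfrak M}\def\fo{\mathfrak o}\def\fc{\mathfrak c}
\def\dbar{\bar\partial}\def\lra{\longrightarrow}\def\wt{\widetilde}
\def\lk{\operatorname{lk}}\def\sgn{\operatorname{sgn}}\def\Res{\operatorname{Res}}
\def\nd{\mathrm d}\def\lr#1{\langle#1\rangle}

\begin{document}

\title{Welschinger Invariants of Threefolds in All Genera}
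\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Welschinger's counts of real rational curves through points in a threefold have been
extended to genus~1, and to all genera if none of the points is real.
We construct invariants in all genera, with any number of real points,
for real-orientable Fano sixfolds whose real locus is rationally null-homologous.
The weight of a curve is a sum, over the orientations of its real locus,
of a sign times a monomial recording the writhe.
The total weight is a finite sum and does not depend on the positions of the points.
For~$\P^3$, the resulting invariants recover Welschinger's in genus~0 and satisfy,
in every genus, the parity vanishing predicted by Walcher.
For half of the pairs $(d,g)$, a signed count of the real degree~$d$ genus~$g$ curves
through a given configuration is thus an explicit function of the writhes and linking numbers
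of curves of lower genus.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{intro_sec}

The number of real solutions of an enumerative problem changes as the constraints move.
A basic task of real enumerative geometry is to find weights that make it constant.
Welschinger~\cite{Wel1} found such weights for the real rational curves through
a conjugation-invariant set of points in a threefold.
Georgieva and Zinger~\cite{GZ1} constructed real Gromov-Witten invariants in all genera,
and these are converted into counts of curves in~\cite{GZ3,NZ}.
Their constraints are conjugate pairs.
Real points are also allowed in genus~1 by \cite[Theorem~1.5]{GZ1}, but not in higher genus.

There is a topological reason for this restriction.
The sign of a curve through a real point depends on a direction of the real locus of the curve
at that point.
Consider a real genus~2 curve whose quotient by the conjugation is a M\"obius band with a hole.
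Sliding the hole around the band reverses one of the two ovals and preserves the other.
If the first oval carries exactly one of the points,
no rule based on the topology of the marked curve can choose between the two signs.

In this paper we sum over all orientations of the real locus and weight each one by its writhe.
The count in a fixed genus then jumps as the points move,
but every jump is cancelled by a change in the writhe of a curve of one lower genus.
This gives invariants in all genera with any number of real points;
see Theorems~\ref{main_thm} and~\ref{genus_thm}.
Theorem~\ref{P3_thm} extends the vanishing theorem of~\cite{GZ3} for~$\P^3$ to these invariants.

\subsection{Weighted counts of real curves}
\label{main_subs}

Let $(X,\omega)$ be a compact connected symplectic manifold of real dimension~6,
$\phi$ be an anti-symplectic involution on~$X$, and $Y=X^{\phi}$.
A \textsf{real bundle pair} is a complex vector bundle~$V$ with a conjugation
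lifting the involution on the base; we write $V^{\phi}$ for its real part.
A \textsf{real orientation} on~$X$, as defined in~\cite{GZ1}, consists of
a rank~1 real bundle pair~$L$, a homotopy class of isomorphisms
$$\psi\colon\Lambda^3_{\C}TX\lra L^{\otimes2}$$
of real bundle pairs, and a spin structure on $TY\oplus2(L^*)^{\phi}$.
The isomorphism~$\psi$ orients~$Y$.
We assume throughout that
\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item $X$ is \textsf{Fano}, i.e.~$c_1(X)=[\omega]$;
\item a real orientation on $X$ is given;
\item a rational 4-chain $\Gamma$ in $X$ with $\partial\Gamma=Y$ is given.
\end{enumerate}
Such a chain exists whenever $b_3(X)=0$.
Examples include $\P^3$ and $(\P^1)^3$ with the standard conjugations.

An $\omega$-compatible almost complex structure~$J$ is \textsf{real} if $\phi^*J=-J$.
We fix a closed $\phi$-invariant tubular neighborhood~$U$ of~$Y$ and
a real~$J_0$ which is integrable near~$U$.
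For a real algebraic Fano threefold, we take $J_0$ to be its complex structure.
In general, $J_0$~exists for small~$U$ by the equivariant Weinstein neighborhood theorem and~\cite{GS}.
Let $\cJ$ be the contractible space of real~$J$ that equal~$J_0$ on~$U$.

For $J\in\cJ$, a \textsf{real $J$-cycle} is a $\phi$-invariant finite sum, with positive integer
coefficients, of images of simple $J$-holomorphic maps from closed connected surfaces.
A \textsf{real curve} is a real $J$-cycle which is a smooth submanifold with all coefficients~1.
It need not be connected.
Its \textsf{genus} is $g(C)=1-\chi(C)/2$, and its \textsf{ovals} are the components of~$C^{\phi}$.

A \textsf{configuration} is a finite $\phi$-invariant subset $P\subset X$.
Its \textsf{type} consists of the number~$l$ of conjugate pairs and
the number of points in each component of~$Y$.
We write $r=|P\cap Y|$.
Let $B\in H_2(X;\Z)$ satisfy
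\begin{equation}\label{dim_e}
\lr{c_1(X),B}=2|P|=2r+4l.
\end{equation}
The normal bundle~$N$ of a real curve~$C$ carries the linearized Cauchy-Riemann operator~$D^N$,
of index $\lr{c_1(X),[C]}$ on real sections.
If $C$ is of class~$B$ and contains~$P$, then
$$\cD_C\colon\Gamma(N)^{\phi}\lra\Omega^{0,1}(N)^{\phi}\oplus\Big(\bigoplus_{p\in P}N_p\Big)^{\phi},
\qquad \xi\lra\big(D^N\xi,\xi|_P\big),$$
has index~0.
We call $(J,P)$ \textsf{regular} for~$B$ if every real $J$-cycle of class~$B$ containing~$P$
is a real curve~$C$ with $\cD_C$ invertible.

An orientation~$o$ of~$C^{\phi}$ is \textsf{admissible} if the oriented link is zero in $H_1(Y;\Q)$.
The empty link has one orientation, which is admissible.
Sections~\ref{sign_sec} and~\ref{writhe_sec} define
a \textsf{sign} $\epsilon(C,o)=\pm1$ and a \textsf{writhe} $w(C,o)\in\Q$.
The latter is the self-linking number of~$C^{\phi}$ in~$Y$,
corrected by the linking number of~$C$ with~$Y$ in~$X$.

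\begin{thm}\label{main_thm}
Suppose $(X,\omega,\phi)$ satisfies (A1)--(A3) and $B$ and $P$ satisfy~\eqref{dim_e}.
The pair $(J,P)$ is regular for a generic $J\in\cJ$.
For every regular pair, there are finitely many real curves~$C$ of class~$B$ containing~$P$,
in all genera together. The sum
\begin{equation}\label{Z_e}
Z_B(q)=\sum_{C}\big(q-q^{-1}\big)^{g(C)-1}\!\!\sum_{o~\mathrm{admissible}}\!\!\epsilon(C,o)\,q^{w(C,o)}
\end{equation}
over these curves is the same for all regular pairs $(J,P)$ with $P$ of a given type.
\end{thm}

\subsection{The invariants in each genus}
\label{genus_subs}

Suppose $Y$ is a rational homology sphere.
All orientations are then admissible, and we write $Z_B^r$ for~\eqref{Z_e}.
Define $F_B^r$ by
$$\sum_{B\neq0}\sum_rF^r_B(q)\frac{s^rt^l}{r!\,l!}Q^B
=\log\bigg(1+\sum_{B\neq0}\sum_rZ^r_B(q)\frac{s^rt^l}{r!\,l!}Q^B\bigg),$$
with $l$ determined by~\eqref{dim_e}.
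We call a curve through~$P$ \textsf{even} if each of its ovals contains an even number of points of~$P$.
Its sign $\epsilon(C)=\epsilon(C,o)$ does not depend on~$o$. Let
$$N_g(J,P)=\sum_C2^{|\pi_0(C^{\phi})|}\epsilon(C),$$
with the sum over the connected even real curves of genus~$g$ and class~$B$ containing~$P$.

\begin{thm}\label{genus_thm}
Suppose in addition that $Y$ is a rational homology sphere, $r\ge1$, and
$c_1(X)$ is divisible by~4 on the classes $B'$ with $\phi_*B'=-B'$.
There are numbers $W^r_{g,B}\in\Q$, independent of $J$ and~$P$, such that
$$F_B^r\big(e^{\lambda/2}\big)=\sum_{g\ge0}W_{g,B}^r\lambda^{g-1}
\qquad\hbox{and}\qquad W_{g,B}^r=N_g(J,P)+R_g(J,P)$$
for generic $J$.
The term $R_g$ is an explicit polynomial in the signs, writhes, and linking numbers of
the connected real curves of genus less than~$g$ through subsets of~$P$.
In particular, $R_0=0$.
\end{thm}

\noindent
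The term $R_g$ is given by~\eqref{cluster_e}; see~\eqref{R1_e} for $g=1$.

\subsection{The projective space}
\label{P3_subs}

For $\P^3$ with the standard conjugation, we take $L=\cO(2)$ and $\psi$ holomorphic.
We choose the spin structure so that a line through two real points has sign~$+1$,
and choose~$\Gamma$ so that a real line has writhe~0.

\begin{thm}\label{P3_thm}
Let $d\in\Z^+$ and let $r\le 2d$ be positive and even.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Up to sign, $W_{0,d}^r/2$ is Welschinger's invariant of~$\P^3$.
\item $Z_d^r(q^{-1})=(-1)^dZ_d^r(q)$. Consequently, $W^r_{g,d}=0$ and
$N_g(J,P)=-R_g(J,P)$ whenever $d-g$ is even.
\end{enumerate}
\end{thm}

\noindent
For conjugate pairs of constraints, the analogous vanishing of the real Gromov-Witten invariants
was predicted in~\cite{Wal} and proved in~\cite{GZ3}.
Example~\ref{low_eg} computes $Z_d^{2d}$ for $d\le3$.

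Our results stop short of the strongest statement one might want.
By Theorem~\ref{genus_thm} and Harnack's inequality, at least $2^{-g-1}|W^r_{g,B}-R_g(J,P)|$
connected real genus~$g$ curves pass through~$P$.
For $g\ge1$ this bound depends on the configuration, and we do not obtain one that does not.
We also do not compute the invariants in general,
or show that $J_0$ itself is regular beyond low degrees.

\subsection{Previous results and outline of the paper}
\label{outline_subs}

The writhe used here is modeled on Viro's encomplexed writhe of real curves in~$\P^3$~\cite{Viro}.
Welschinger~\cite{Wel2} used linking numbers to correct counts of disks with boundary constraints.
Ekholm and Shende~\cite{ES} discovered that the wall-crossings for oriented bordered curves
in Calabi-Yau threefolds are the HOMFLYPT skein relations.
The cancellation between adjacent genera and the use of a bounding 4-chain come from their work.
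The signs in that theory are analyzed by Parker~\cite{Par},
and Shende and Zhang~\cite{SZ} recover the invariants of~\cite{Wel2} from it.

The quotient of a real curve need not be orientable, and both smoothings of each real node occur.
The relevant relation is therefore the Dubrovnik form of Kauffman's skein relation~\cite{Kau},
as the physics of~\cite{SV} suggests.
We use its $\mathrm O(2)$ solution, which is a sum over orientations.
This sum supplies the directions that real point constraints require.
Our signs are defined through an anti-linear reference operator, in the manner of Taubes~\cite{Tau}.
Our use of cycles in place of stable maps follows \cite{DW1,DW2,DIW}.

Section~\ref{sign_sec} defines the signs.
Section~\ref{writhe_sec} defines the writhe and proves the skein relation for the weights.
Theorem~\ref{main_thm} is established in Section~\ref{pf_sec};
the key step is the comparison of orientations in Proposition~\ref{orient_prp}.
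Theorems~\ref{genus_thm} and~\ref{P3_thm} are proved in Section~\ref{app_sec}.

\section{Signs of real curves}
\label{sign_sec}

In this section, $C$ is a closed, possibly disconnected, Riemann surface with
an anti-holomorphic involution, also denoted by~$\phi$,
and an equivariant $J$-holomorphic immersion into~$X$.
We denote its canonical, trivial, and normal bundles by $\cK$, $\cO$, and~$N$.

\subsection{A reference operator}

The real Cauchy-Riemann operators on a real bundle pair~$V$ over~$C$ form an affine space.
An orientation of the determinant line of one of them thus orients all of them;
we call this an \textsf{index orientation} of~$V$.
Index orientations of two of $V$, $V'$, and $V\oplus V'$ determine one of the third.
We use this only for summands whose index is even over each component of~$C/\phi$.
The order of the summands and of the components is then immaterial.

A double $2V=V\oplus V$ has a canonical index orientation,
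because $D\oplus D$ commutes with the complex structure $(\xi_1,\xi_2)\to(-\xi_2,\xi_1)$.

Let $\mu\ge0$ be a $\phi$-invariant function on~$C$ and $\nu\ge0$ be a two-form with $\phi^*\nu=-\nu$,
neither of which vanishes identically on any component.
Define a real Cauchy-Riemann operator on $\cK\oplus\cO$ by
$$A(\alpha,f)=\big(\nd\alpha+i\bar f\nu,\ \dbar f+\mu\bar\alpha\big).$$

\begin{lmm}\label{A_lmm}
Suppose $A(\alpha,f)=0$, where $\alpha$ is allowed finitely many simple poles outside
the supports of $\mu$ and~$\nu$.
Then $\sum\Res(f\alpha)\ge0$, with equality only if $\alpha=0$ and $f=0$.
\end{lmm}

\begin{proof}
Away from the poles, $\nd(f\alpha)=-\mu\,\bar\alpha\wedge\alpha-i|f|^2\nu$. By Stokes' theorem,
$$\sum\Res(f\alpha)=\frac1{2\pi i}\int_C\mu\,\bar\alpha\wedge\alpha+\frac1{2\pi}\int_C|f|^2\nu.$$
Both terms on the right are non-negative.
If they vanish, then $\mu\alpha=0$ and $f\nu=0$.
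Thus, $\alpha$ and $f$ are meromorphic and vanish on an open subset of every component.
\end{proof}

\noindent
On sections without poles, $A$ is injective and of index~0, and so invertible.
This gives $\cK\oplus\cO$ an index orientation.
It does not depend on $(\mu,\nu)$, since these pairs form a convex set.

\subsection{Orienting the normal operator}

The map $n_1\wedge n_2\to(v\to v\wedge n_1\wedge n_2)$ identifies $\Lambda^2N$ with
$\cK\otimes\Lambda^3TX$.
Together with~$\psi$, it identifies $\Lambda^4(N\oplus2L^*)$ with~$\cK$.
A \textsf{framing} of~$C$ is an isomorphism of real bundle pairs
$$\Phi\colon N\oplus2L^*\lra(\cK\oplus\cO)\oplus2\cO$$
whose determinant is homotopic to this identification through isomorphisms of real bundle pairs.
A framing determines an index orientation $\fo(\Phi)$ of~$N$.

Let $v$ be a nowhere zero vector field tangent to an oval, $v^*$ be the dual section of~$\cK^{\phi}$,
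and $e_1,e_2,e_3$ be the unit sections of the three copies of~$\cO$. Then
\begin{equation}\label{frame_e}
\big(v,\Phi^{-1}v^*,\Phi^{-1}e_1,\Phi^{-1}e_2,\Phi^{-1}e_3\big)
\end{equation}
is a loop of oriented frames of $TY\oplus2(L^*)^{\phi}$, well-defined up to homotopy.
Replacing $v$ by~$-v$ changes it by a constant rotation.
Let $\delta(\Phi)\in\Z_2$ be the parity of the number of ovals for which~\eqref{frame_e}
lifts to a closed loop in the spin structure.

\begin{lmm}\label{framing_lmm}
Framings exist, and the index orientation $\fo_C=(-1)^{\delta(\Phi)}\fo(\Phi)$ does not depend on~$\Phi$.
It varies continuously in families of immersions and is multiplicative under disjoint unions.
\end{lmm}

\begin{proof}
By homotopy lifting, it is enough to consider framings with a fixed determinant.
These are the equivariant sections of a bundle over~$C$ with fiber $\mathrm{SL}_4\C$.
Over~$C^{\phi}$, they take values in a subbundle with connected fiber $\mathrm{SL}_4\R$,
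so a section over~$C^{\phi}$ exists.
The involution is free on $C-C^{\phi}$, and $\mathrm{SL}_4\C$ is 2-connected.
Every section over~$C^{\phi}$ therefore extends to~$C$, uniquely up to homotopy.

Two framings thus differ, up to homotopy, by one element of $\pi_1(\mathrm{SL}_4\R)=\Z_2$ for each oval.
An automorphism of determinant~1 which is non-trivial in this sense along exactly $k$~ovals
acts on the index orientations by $(-1)^k$; see~\cite{Cre,GZ0}.
It also changes $\delta$ by~$k$. This proves the independence.
The last two claims follow because framings persist under small deformations and
can be chosen component by component.
\end{proof}

\begin{dfn}\label{sign_dfn}
Let $C$ be a real curve containing~$P$ and $o$ be an orientation of~$C^{\phi}$.
For $p\in P\cap Y$, orient $N_p^{\phi}$ by~$o$ and the orientation of~$Y$.
For a conjugate pair, give $(N_p\oplus N_{\phi(p)})^{\phi}\approx N_p$ the complex orientation;
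since $N$ has rank~2, the choice of point in the pair does not matter.
Along with~$\fo_C$, this orients $\det\cD_C$.
If $\cD_C$ is invertible, the \textsf{sign} $\epsilon(C,o)$ compares this orientation
with the canonical one.
\end{dfn}

\noindent
The sign is multiplicative under disjoint unions.
Reversing $o$ on an oval containing $k$ points of~$P$ multiplies it by $(-1)^k$.

\section{The writhe}
\label{writhe_sec}

\subsection{Definition}

Let $C$ be a real curve and $o$ be an admissible orientation of $K=C^{\phi}$.
Choose a vector field~$v$ on~$Y$ whose normal component along~$K$ is nowhere zero,
and let $K_v$ be the push-off of~$K$ along~$v$.
Using a $\phi$-invariant metric, define
$$Y_{\rho}=\big\{\exp_y\big(\rho J_0v(y)\big)\colon y\in Y\big\}.$$
Adding the trace of this isotopy to~$\Gamma$ gives a chain $\Gamma_{\rho}$ with boundary~$Y_{\rho}$.
The tangent planes of~$C$ along~$K$ are $TK\oplus J_0TK$.
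Thus, $C$ is disjoint from~$Y_{\rho}$ for all small $\rho>0$, and
the intersection number $C\cdot\Gamma_{\rho}$ is defined and independent of such~$\rho$ and of the metric.

\begin{lmm}\label{writhe_lmm}
There is a sign $\fc=\pm1$, depending only on orientation conventions, such that
$$w(C,o)=\lk_Y(K,K_v)+\fc\,(C\cdot\Gamma_{\rho}),\qquad 0<\rho\ll1,$$
is independent of~$v$.
\end{lmm}

\begin{proof}
Join two choices by a generic path~$v_s$.
Its normal component~$v_s^{\perp}$ is a section of~$N^{\phi}$ over $K\times[0,1]$ with transverse zeros.
The first term changes by the signed number of these zeros.
The number $C\cdot\Gamma_{\rho}$ changes by the intersection number of~$C$ with
the map $(y,s)\to\exp_y(\rho J_0v_s(y))$.

Identify the normal bundle of~$Y$ with~$TY$ by~$J_0$ and rescale its fibers by~$1/\rho$.
This map becomes $(y,s)\to(y,v_s(y))$, and $C$ converges in~$C^1$ on compact sets to $TK\subset TY$.
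The intersection points for small~$\rho$ thus correspond to the zeros of~$v_s^{\perp}$.
If $\gamma(\theta)$ parametrizes~$K$, then both the sign of a zero and the sign of
the corresponding intersection point equal
$\sgn\det(\gamma',\partial_{\theta}v_s^{\perp},\partial_sv_s^{\perp})$, up to universal signs.
\end{proof}

\noindent
A field~$v$ suitable for~$C$ is suitable for all nearby curves.
Therefore, $w$ is constant in families of real curves.
If $Y$ is a rational homology sphere, then
\begin{equation}\label{wadd_e}
w(C_1\sqcup C_2,o_1\sqcup o_2)=w(C_1,o_1)+w(C_2,o_2)+2\lk_Y\big(C_1^{\phi},C_2^{\phi}\big).
\end{equation}

\subsection{The skein relation}
\label{skein_subs}

A \textsf{nodal curve} $C_0$ is the image of a real $J$-holomorphic immersion of a surface~$\wt C$
which is injective except for one double point, with distinct tangent lines.
This point lies in~$Y$, where $J$ is integrable.
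By the Morse lemma, there are holomorphic coordinates $(x_1,x_2,x_3)$ near it,
real and positively oriented on~$Y$, in which
$$C_0=\big\{x_2^2-\kappa x_1^2=0,\ x_3=0\big\},\qquad \kappa=\pm1.$$
The branches are $x_2=\zeta x_1$ with $\zeta^2=\kappa$.
They are real if $\kappa=1$ and conjugate if $\kappa=-1$.
After rescaling, this description holds near the polydisk
$\Delta=\{|x_1|\le1,\,|x_2|\le2,\,|x_3|\le1\}$.

We consider real curves which are $C^1$-close to~$C_0$ away from the node and which,
in real holomorphic coordinates close to~$x$, are given in~$\Delta$ by one of
\begin{equation}\label{models_e}
C_{\tau}\colon\ x_2^2-\kappa x_1^2=\tau,\ \ x_3=0;\qquad\qquad
\wt C_h\colon\ x_2=\zeta x_1,\ \ x_3=\zeta h\quad(\zeta^2=\kappa).
\end{equation}
Here $\tau$ and $h$ are small nonzero real numbers.
We write $C_{\pm}$ and $\wt C_{\pm}$ according to their signs.
The genera satisfy $g(C_{\pm})=g(\wt C_{\pm})+1$.

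Suppose finitely many points are marked on $C_0^{\phi}-\Delta$, each with a tangent direction.
Carry them over to the nearby curves~$C$.
Let $n(o)$ be the number of these points at which $o$ disagrees with the chosen direction, and define
$$\lr{C}=\sum_{o~\mathrm{admissible}}(-1)^{n(o)}q^{w(C,o)},\qquad z=q-q^{-1}.$$

\begin{prp}\label{skein_prp}
With the notation above,
$\lr{\wt C_+}-\lr{\wt C_-}=-\kappa z\big(\lr{C_+}-\lr{C_-}\big)$.
\end{prp}

\begin{proof}
In $\Delta$, use $v=\partial/\partial x_3$ and the Euclidean metric.
Then $Y_{\rho}$ is given by $x_1,x_2\in\R$ and $\mathrm{Im}\,x_3=\rho$.
Fix a small $\rho_0>0$ and take $|\tau|,|h|\ll\rho_0$.
The four curves have the same intersection number with~$\Gamma_{\rho_0}$.

Suppose $\kappa=1$. The coordinate~$x_3$ is real on all four curves in~$\Delta$,
so none of them meets $Y_{\rho}$ for $0<\rho\le\rho_0$.
Thus, the writhes of orientations that agree outside~$\Delta$ differ only by the signs of
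the crossings in the projection of $\Delta\cap Y$ to the $(x_1,x_2)$-plane.
Such orientations also have the same~$n(o)$ and the same class in~$H_1(Y)$.
An orientation outside~$\Delta$ that extends to one of the four curves enters~$\Delta$ twice
and leaves it twice. There are three cases.
\begin{enumerate}[label=$\bullet$,leftmargin=*]
\item Both entries have the same sign of~$x_2$.
The orientation extends to $\wt C_{\pm}$ and~$C_-$ only, and the crossing of~$\wt C_{\pm}$ has sign~$\pm1$.
\item Both entries have the same sign of~$x_1$.
The orientation extends to $\wt C_{\pm}$ and~$C_+$ only, and the crossing of~$\wt C_{\pm}$ has sign~$\mp1$.
\item The entries are opposite.
The orientation extends to $C_+$ and~$C_-$ only, with equal writhes.
\end{enumerate}
In each case, the contributions to the two sides of the claimed identity agree.

Suppose $\kappa=-1$. Only $C_+$ has real points in~$\Delta$.
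They form a small circle with zero self-linking, unlinked from the other ovals.
Since $C_{\pm}$ do not meet~$Y_{\rho}$, it follows that $\lr{C_+}=2\lr{C_-}$.
The curve~$\wt C_h$ meets $Y_{\rho}$ only for $\rho=|h|$,
at one point of the branch $\zeta=i\sgn h$, and is transverse to the trace of the isotopy there.
The biholomorphism $x_2\to-x_2$ exchanges the cases $h>0$ and $h<0$ and reverses the orientation of the trace.
Thus,
$$w(\wt C_h,o)=w(C_-,o)+\fc'\sgn h$$
for a universal sign~$\fc'$. The proposition follows once we show that $\fc'=1$.

Consider the twisted cubics $t\to(t^2-a,\,t^3-at,\,t)$ in~$\P^3$, with $a\in\R$ small and
$v=\partial/\partial x_3$ near the origin.
They are embedded for all~$a$ and so have equal writhes.
For $a>0$, the projection has a positive crossing at $t=\pm\sqrt a$.
For $a<0$, it has no crossing, and the curve instead meets the trace at $t=i\sqrt{|a|}$.
Since $x_2=tx_1$ along the curve, this intersection has the same sign as that of~$\wt C_h$ with $h>0$.
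Therefore, $\fc'=1$.
\end{proof}

\section{Proof of Theorem~\ref{main_thm}}
\label{pf_sec}

\subsection{One-parameter families}

We use two known facts.
\begin{enumerate}[label=(C\arabic*),leftmargin=*]
\item If $J_k\to J$ smoothly, every sequence of $J_k$-holomorphic cycles of bounded area
has a subsequence converging to a $J$-holomorphic cycle,
as currents and in the Hausdorff sense on supports; see~\cite{DW1}.
This rests on the compactness of integral currents and the regularity theorem of~\cite{DSS}.
\item Near a point where the limit is smooth and of multiplicity~1,
the cycles are eventually graphs over it and converge smoothly.
This is Allard's theorem~\cite{All}; see also~\cite{DIW}.
\end{enumerate}

Let $(J_t,P_t)$, $t\in[t_-,t_+]$, be a smooth path between two regular pairs.
Denote by $\fM$ the set of pairs $(t,C)$ such that $C$ is a real $J_t$-cycle of class~$B$ containing~$P_t$.
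It is compact by~(C1).

\begin{lmm}\label{generic_lmm}
For a generic path $J_t$ with the given endpoints, every cycle in~$\fM$ is either a real curve
or a nodal curve whose node is not in~$P_t$.
The space of their normalizations is a transversely cut out 1-manifold,
and the condition of having a node is cut out transversely in it.
For a fixed~$P$ and a generic $J\in\cJ$, the pair $(J,P)$ is regular.
\end{lmm}

\begin{proof}
The support of a real cycle is the image of an equivariant map~$u$ from a smooth surface
which is injective outside a finite set.
Since $\omega$ is exact on~$U$, every component of~$u$ has an open set of injective points in $X-U$.
Near the image of such a point $J$ can be varied freely, with the conjugate variation made near its conjugate.
By unique continuation, the universal linearized operator is then surjective,
even on the real sections that vanish to second order on a given finite set.
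This is the argument of \cite[Section~3.4]{MS} and~\cite{OZ}.
The evaluation of 1-jets at distinct points is thus a submersion on the universal moduli space.
By the Sard-Smale theorem, all the loci below have their expected dimensions
over the interior of a generic path.

If $u$ has class $B'$ and passes through~$P_t$, it moves in a family of dimension at most
$$\lr{c_1(X),B'}-2|P|+1=1-\lr{c_1(X),B-B'}.$$
By (A1) and (A2), $c_1(X)$ is positive and even on each component of a cycle.
Thus, every cycle in~$\fM$ has all coefficients~1.
The further degenerations have the following codimensions:
\begin{center}
\begin{tabular}{lc}
$u(a)=u(b)$, with $a,b$ both real or conjugate to each other & 1\\
$u(a)=u(b)$ for any other pair $a\neq b$ & $\ge2$\\
$u(a)=u(b)$ for two different pairs $\{a,b\}$ & $\ge2$\\
a point of $P_t$ with more than one preimage & $\ge2$\\
a zero of $\nd u$ & $\ge2$\\
a double point with equal tangent lines & $\ge3$
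\end{tabular}
\end{center}
Only the first occurs in a generic path. For a single generic~$J$, none occurs.
\end{proof}

\noindent
By (C2) and the implicit function theorem, $\fM$ is a 1-manifold near each real curve,
with boundary over~$t_{\pm}$.
For the same reason, the curves for a regular pair are isolated.
By~(C1), there are finitely many of them.

\subsection{A neighborhood of a nodal curve}
\label{nbhd_subs}

Let $(t_0,C_0)\in\fM$ be nodal.
Choose coordinates as in Section~\ref{skein_subs}, with $\Delta$ disjoint from~$P_{t_0}$.
Denote by $\cA$ the Banach algebra of holomorphic functions of class $C^{1,1/2}$ on the disk $|x_1|\le1$
that are real on the real axis.
Let $C^{\circ}$ be~$C_0$ with the part of $\Delta$ over $|x_1|<1/2$ removed.
We describe surfaces near~$C^{\circ}$ as graphs of normal sections,
using the planes $x_1=\mathrm{const}$ as the normal fibers in~$\Delta$.

Let $\cB$ be the set of small real $C^{1,1/2}$-sections over~$C^{\circ}$ whose two sheets
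over $1/2\le|x_1|\le1$ have the form
\begin{equation}\label{family_e}
x_2=f_1+f_2y,\qquad x_3=f_3+f_4y+\frac{hy}{x_1-c},\qquad
y=\zeta(x_1-c)\sqrt{1+\frac{\kappa\tau}{(x_1-c)^2}}\,,
\end{equation}
with $f_1,f_2-1,f_3,f_4\in\cA$ and $c,\tau,h\in\R$ small.
Thus, $y^2=\kappa(x_1-c)^2+\tau$.
The derivative of~\eqref{family_e} at~$C_0$ is
\begin{equation}\label{deriv_e}
\dot x_2=\dot f_1+\zeta(x_1\dot f_2-\dot c)+\frac{\dot\tau}{2\zeta x_1},\qquad
\dot x_3=\dot f_3+\zeta(x_1\dot f_4+\dot h).
\end{equation}
It is injective with closed complemented image.
Therefore, $\cB$ is a Banach manifold, and $\tau$ and~$h$ are smooth functions on it.
By~\eqref{deriv_e}, the tangent space $T=T_{C_0}\cB$ consists of the real normal sections
of~$\wt C$ which in~$\Delta$ are the sum of a holomorphic section and a real multiple of
$(2x_2)^{-1}\partial/\partial x_2$.

If $\tau h=0$, an element of~$\cB$ extends to a closed surface.
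In the coordinates $(x_1-c,\,y,\,x_3-f_3-f_4y)$ with $y=(x_2-f_1)/f_2$,
it is given by~\eqref{models_e}.

Conversely, every cycle in~$\fM$ near $(t_0,C_0)$ arises in this way.
By~(C2), it is a graph over~$C^{\circ}$.
In~$\Delta$, it is an analytic double cover of the $x_1$-disk.
Let $f_1$ and $f_3$ be the averages of $x_2$ and~$x_3$ over the two sheets.
Then $(x_2-f_1)^2$ is a holomorphic function of~$x_1$ close to $\kappa x_1^2$.
By the Weierstrass preparation theorem, it equals $f_2^2\big(\kappa(x_1-c)^2+\tau\big)$.
The product $(x_3-f_3)y$ is also a holomorphic function of~$x_1$, and it vanishes wherever $y$ does.
If $\tau\neq0$, it is divisible by~$y^2$, which gives~\eqref{family_e} with $h=0$.
If $\tau=0$, it is divisible by $x_1-c$, which again gives~\eqref{family_e}.
The parameters are small by the maximum principle.

The conditions that the graph of $\xi\in\cB$ be $J_t$-holomorphic and contain~$P_t$
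form a smooth equation $\cF(t,\xi)=0$.
It takes values in the space of real $C^{0,1/2}$ normal-valued $(0,1)$-forms
vanishing in~$\Delta$, together with the normal spaces at the points.

The operator $\dbar$ is surjective on a compact bordered surface with no closed components.
Restricting a Cauchy-Riemann operator which equals~$\dbar$ in~$\Delta$
to the sections holomorphic in~$\Delta$, and its target to the forms vanishing in~$\Delta$,
therefore changes neither its kernel nor its cokernel.
We make this restriction without further comment.
In particular, the restriction of $\nd\cF$ to $\ker\nd\tau\subset T$ is~$\cD_{\wt C}$.
Along $\{\tau=0\}$, the curve has a node exactly when $h=0$.
By Lemma~\ref{generic_lmm}, $(\cF,\tau,h)$ is thus a local diffeomorphism at $(t_0,C_0)$.
We have proved the following.

\begin{lmm}\label{cross_lmm}
Near $(t_0,C_0)$, the set $\cS=\cF^{-1}(0)$ is a surface with coordinates $(\tau,h)$.
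A neighborhood of $(t_0,C_0)$ in~$\fM$ is the union of the arc $I=\{h=0\}$ of curves~$C_{\tau}$
and the arc $\wt I=\{\tau=0\}$ of curves~$\wt C_h$.
\end{lmm}

\subsection{Comparison of orientations}

Choose tangent directions to the real locus at the real points of~$P_t$,
continuously along an arc in~$\fM$.
As in Definition~\ref{sign_dfn}, these directions and~$\fo_C$ orient $\det\cD_C$ and thus the arc.
Where $\cD_C$ is invertible, $t$ increases along the arc if and only if the resulting sign is~$+1$.
Near a nodal curve, we use the same directions on $I$ and~$\wt I$.

\begin{prp}\label{orient_prp}
The orientations of $I$ and $\wt I$ extend continuously across $(t_0,C_0)$.
The function~$h$ increases along~$\wt I$ if and only if $\kappa\tau$ increases along~$I$.
\end{prp}

\begin{proof}
We first construct framings on all curves of $I\cup\wt I$.
We then compare the orientations~$\fo(\Phi)$, and finally the parities~$\delta(\Phi)$.

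\medskip\noindent
\emph{Framings.}
Let $\Omega=\nd x_1\wedge\nd x_2\wedge\nd x_3$.
Since the coordinates are positively oriented, we can assume that $\psi$ is given near~$\Delta$ by~$\Omega$
and a real trivialization of~$L$.
For each of the curves~\eqref{models_e}, including $\wt C_0=\wt C$, define $\Phi$ in~$\Delta$ to be
the sum of the induced trivialization of~$2L^*$ and the holomorphic isomorphism
\begin{equation}\label{Philoc_e}
N\lra\cK\oplus\cO,\qquad n\lra\big(\Omega(\cdot,n,\partial/\partial x_3),\ \nd x_3(n)\big).
\end{equation}
It has the required determinant.
Extend it to a framing of~$\wt C$ as in the proof of Lemma~\ref{framing_lmm}.
The other curves are close to~$\wt C$ outside~$\Delta$, so this gives a continuous family of framings.

By~\eqref{deriv_e}, the isomorphism~\eqref{Philoc_e} carries an element of~$T$ to a pair $(\alpha,f)$
in~$\Delta$ such that $f$ and $\alpha-\dot\tau\,\nd x_1/2x_2$ are holomorphic on both branches.
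On the branch~$\zeta$, the form $\alpha$ has residue $\dot\tau/2\zeta$ at the node,
and $f$ has value $\dot f_3(0)+\zeta\dot h$. Thus,
\begin{equation}\label{res_e}
\sum\Res(f\alpha)=\dot\tau\dot h.
\end{equation}

\medskip\noindent
\emph{The orientations $\fo(\Phi)$.}
Take $\mu$ and $\nu$ supported outside~$\Delta$, and take the operator~$D_{L^*}$ on~$L^*$
to equal~$\dbar$ in~$\Delta$.
Using~$\Phi$, join $D^N\oplus2D_{L^*}$ to $A\oplus2\dbar$ by the straight-line homotopy.
All operators in this homotopy equal~$\dbar$ in~$\Delta$.

Along~$\wt I$, the orientation $\fo(\Phi)$ is clearly continuous.
Along~$I$, the holomorphic sections of $\cO$ and~$\cK$ over $C_{\tau}\cap\Delta$ are
$$g_1+g_2y\qquad\hbox{and}\qquad(g_1+g_2y)\,\nd x_1/y,\qquad g_1,g_2\in\cA.$$
Their restrictions to the two annuli form closed subspaces that vary continuously through $\tau=0$.
At $\tau=0$, they consist of the functions with equal values at the node and of
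the forms with at most simple poles and opposite residues.
The whole homotopy is thus a continuous family of Fredholm operators over~$I$.
Its normal part at $\tau=0$ starts at the restriction of $\nd\cF$ to $\ker\nd h\subset T$.
By~\eqref{res_e} and Lemma~\ref{A_lmm}, $A$ is still invertible at $\tau=0$.
Therefore, $\fo(\Phi)$ extends continuously along~$I$.

For $\theta\in[0,1]$, let $\ell_{\theta}=(1-\theta)\,\nd\tau+\theta\,\nd h$.
The index~0 operators $(\nd\cF,\ell_0)$ and $(\nd\cF,\ell_1)$ on~$T$ inherit orientations from~$\fo(\Phi)$
along $\wt I$ and~$I$, respectively.
We claim that these correspond under the path $(\nd\cF,\ell_{\theta})$.

For the summands $2L^*$ and~$2\cO$, passing from $\wt I$ to~$I$ imposes a matching condition at the node.
This condition is linear for the complex structures on these doubles, and $\Phi$ identifies its two versions.
It thus has no effect on the comparison.
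The oriented normal spaces at the points of~$P_{t_0}$ are also the same on both sides.
By the homotopy above, the claim then reduces to the corresponding claim for the operators
$(A,\ell_{\theta})$ on the pairs $(\alpha,f)$.
If $(\alpha,f)$ is in the kernel of one of these, then $\dot\tau\dot h\le0$.
By~\eqref{res_e} and Lemma~\ref{A_lmm}, $(\alpha,f)=0$.
All operators $(A,\ell_{\theta})$ are therefore invertible, and the claim follows.

With the parameter~$t$ included, $(\nd\cF,\ell_{\theta})$ is surjective.
Its kernel is spanned by the tangent vector $(\dot\tau,\dot h)=(-\theta,1-\theta)$ of~$\cS$.
With respect to $\fo(\Phi)$, the function $h$ thus increases along~$\wt I$ if and only if
$\tau$ decreases along~$I$.

\medskip\noindent
\emph{The parities $\delta(\Phi)$.}
It remains to show that $\delta$ is the same for $C_+$ and~$C_-$, and that
it differs from its value for~$\wt C$ exactly when $\kappa=1$.
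In~$\Delta$, the frame~\eqref{frame_e} consists of a tangent and a normal vector to a curve in
the $(x_1,x_2)$-plane, followed by three constant vectors.
If $\kappa=-1$, the real loci differ only by the small circle of~$C_+$.
Its frame makes one full turn, and so does not contribute to~$\delta$.

Suppose $\kappa=1$.
The four ends of the real locus in~$\Delta$ are joined outside~$\Delta$ by two arcs.
The frames along each arc give one of the two bijections between the spin lifts of the frames at its ends.
Replacing this bijection with the other one changes $\delta$ by~1 for each of $C_+$, $C_-$, and~$\wt C$.
The differences can thus be computed with both arcs immersed in the $(x_1,x_2)$-plane and framed as in~$\Delta$.
The frame of a closed plane curve lifts to a loop if and only if its rotation number is even.
By Whitney's formula, this happens if and only if it has an odd number of double points.
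Two closed plane curves cross an even number of times.
Thus, $\delta$ is the parity of the total number of crossings in the diagram.
The diagrams of $C_+$ and~$C_-$ have the same number of crossings, and that of~$\wt C$ has one more.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{main_thm}}}]
The existence of regular pairs and the finiteness were shown above.
Two regular pairs with configurations of the same type can be joined by a path as in Lemma~\ref{generic_lmm}.
By Lemma~\ref{cross_lmm}, $\fM$ is then a compact graph.
Its 4-valent vertices are the nodal curves, and its 1-valent vertices are the curves over~$t_{\pm}$.

On each arc of~$\fM$, choose directions at the real points of~$P_t$.
Orient the arc accordingly and give it the coefficient $z^{g(C)-1}\lr{C}$, which is constant along it.
Reversing one of the directions negates both the orientation and the coefficient.
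We thus obtain a well-defined 1-chain.
By Proposition~\ref{orient_prp}, the coefficient of a 4-valent vertex in its boundary is
$$\pm z^{g(\wt C)-1}\Big(\lr{\wt C_+}-\lr{\wt C_-}+\kappa z\big(\lr{C_+}-\lr{C_-}\big)\Big).$$
This vanishes by Proposition~\ref{skein_prp}.
The coefficients of the 1-valent vertices add up to the difference of the sums~\eqref{Z_e} over $t_+$ and~$t_-$.
Since the coefficients of a boundary add up to zero, these two sums are equal.
\end{proof}

\section{Applications and examples}
\label{app_sec}

\subsection{The genus expansion}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{genus_thm}}}]
Choose $J$ regular for every $\phi$-invariant subset of~$P$ and every class satisfying~\eqref{dim_e} for it.
By~(C1), only finitely many classes contribute.
Each curve in~\eqref{Z_e} is a disjoint union of real curves $C_1,\ldots,C_k$ with $C_i/\phi$ connected.
Since $\cD_C$ is invertible, each $C_i$ satisfies~\eqref{dim_e} for $P\cap C_i$.
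Conversely, any such curves through the blocks of a partition of~$P$ are disjoint by regularity.

Write $\lk_{ij}=\lk_Y(C_i^{\phi},C_j^{\phi})$.
By~\eqref{wadd_e} and the multiplicativity of the sign, the weight of the oriented union is
the product of the weights of the~$C_i$ and of the factors $1+(q^{2\lk_{ij}}-1)$ with $i<j$.
Expanding the last product gives a sum over graphs on $\{1,\ldots,k\}$.
By the exponential formula, the logarithm keeps the connected graphs~$G$:
\begin{equation}\label{cluster_e}
F_B^r\big(e^{\lambda/2}\big)=\sum_{\{(C_i,o_i)\}}\ \sum_{G}\
\prod_{i=1}^k\frac{\epsilon(C_i,o_i)\,e^{\lambda w(C_i,o_i)/2}}{(2\sinh(\lambda/2))^{1-g(C_i)}}
\prod_{\{i,j\}\in G}\!\big(e^{\lambda\lk_{ij}}-1\big).
\end{equation}
Since $r\ge1$, every $C_i$ in a nonzero term has real points and so is connected.
The order of such a term in~$\lambda$ is at least $\sum_ig(C_i)+b_1(G)-1$.
This gives the form of the expansion.

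A term containing a curve of genus at least~$g$ contributes to $\lambda^{g-1}$ only at leading order,
and only if $G$ is a tree.
If $k\ge2$, this tree has a leaf~$C_i$.
By~\eqref{dim_e} and the divisibility assumption, $C_i$ contains an even number of real points of~$P$.
Reversing $o_i$ on all ovals thus preserves its sign and negates its linking number with its neighbor.
These terms cancel in pairs.
The terms with $k=1$ and $g(C_1)=g$ add up to $N_g(J,P)$, since the sum over orientations vanishes
unless $C_1$ is even.
The remaining terms involve only curves of genus less than~$g$.
Their contribution to the coefficient of~$\lambda^{g-1}$ is $R_g(J,P)$.
\end{proof}

\noindent
The same reversal shows that a monomial in the linking numbers of rational curves cancels
unless each index occurs in it an even number of times. It follows that
\begin{equation}\label{R1_e}
R_1=\sum_{C}\epsilon(C)w(C)+2\!\sum_{\{C_1,C_2\}}\!\epsilon(C_1)\epsilon(C_2)\lk_{12}^2
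+\sum_{k\ge3}2^k\!\!\sum_{\{C_1,\ldots,C_k\}}\prod_{i=1}^k\epsilon(C_i)\sum_{G}\prod_{\{i,j\}\in G}\!\lk_{ij}\,.
\end{equation}
Here all curves are rational with real points, each union has class~$B$ and contains~$P$,
and $G$ runs over the cycles through all $k$ vertices.

\subsection{Curves in $\P^3$}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{P3_thm}}}]
(1) For a general~$P$, the genus~0 stable maps through~$P$ for the standard complex structure are
regular embeddings of~$\P^1$.
By Gromov's compactness theorem, $W^r_{0,d}$ can be computed from them.
The real degree~$d$ immersions of~$\P^1$ with its standard conjugation form
the complement of a subset of codimension at least~2 in~$\R\P^{4d+3}$.
This space is connected, so $\fo_C$ induces one of its two orientations.
Up to an overall sign, $\epsilon(C,o)$ is therefore the local degree of the evaluation map.
The sum of these local degrees over the pairs $(C,o)$ is twice Welschinger's invariant,
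up to sign; see~\cite{Cho,Sol}.

(2) Let $\sigma$ negate one homogeneous coordinate. We can assume that $U$ is $\sigma$-invariant,
so that $\sigma$ takes regular pairs to regular pairs.
It preserves the orientation of~$\P^3$ and reverses that of~$\R\P^3$.
Therefore, $w(\sigma C,\sigma o)+w(C,o)$ is the intersection number of~$C$ with a fixed 4-cycle.
It vanishes for lines, and so for all curves.

A framing of $\sigma C$ gives a framing of~$C$ after the $\cK$-component is negated.
This negation acts on index orientations by $(-1)^{g(C)-1}$.
The frames~\eqref{frame_e} of the two curves are related by~$\sigma$ followed by
the negation of the second vector.
This operation changes the spin structure by an element~$a$ of $H^1(\R\P^3;\Z_2)=\Z_2$,
and so changes $\delta$ by~$ad$.
The orientations of the $r$~planes $N_p^{\phi}$ are reversed, but $r$ is even. Thus,
$$\epsilon(\sigma C,\sigma o)=(-1)^{g(C)-1+ad}\epsilon(C,o).$$
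All lines through two real points have the same sign, so $a=1$.
Computing~\eqref{Z_e} from the pair $(\sigma_*J,\sigma P)$ now gives $Z_d^r(q)=(-1)^dZ_d^r(q^{-1})$.
The same identity follows for~$F_d^r$. Thus, $W_{g,d}^r=0$ unless $g-1\equiv d$ modulo~2.
\end{proof}

\begin{eg}\label{low_eg}
Let $P\subset\R\P^3$ consist of $2d$ general points with $d\le3$, and set $u=q+q^{-1}$.
The cycles of degree~$d$ through~$P$ are the unions of $d$~disjoint lines and,
for $d=3$, one twisted cubic. The standard complex structure is regular.
Two disjoint oriented lines have linking number $\pm1/2$, so
$$Z_1^2=\frac2z\,,\qquad Z_2^4=\frac{6u}{z^2}\,,\qquad F_2^4=\frac{6}{u+2}\,.$$

For $d=3$, we can assume that the cubic is $t\to(t^2,\,t^3-t,\,\eta t)$ with $\eta=\pm1$.
Let $\epsilon_{\eta}$ and $w_{\eta}$ be its sign and writhe.
A triple of lines with $8\lk_{12}\lk_{13}\lk_{23}=e$ contributes
$$z^{-3}\big(2q^{3e}+6q^{-e}\big)=(u/z)^3+e.$$
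The 15 triples correspond to the chord diagrams on six points of a circle.
By the Vandermonde formula, a diagram with $m$~crossings has $e=(-1)^m\eta$.
There are $5,6,3,1$ diagrams with $m=0,1,2,3$, respectively. Thus,
$$Z_3^6=15(u/z)^3+\eta+2\epsilon_{\eta}q^{w_{\eta}}/z.$$
The two cubics are joined through a plane nodal cubic by a single crossing change, so $w_+-w_-=2$.
The right-hand side is then independent of~$\eta$ only if $\epsilon_{\eta}=-1$ and $w_{\eta}=\eta$.
Therefore,
$$Z_3^6=15(u/z)^3-u/z.$$
Neither the contribution of the lines nor that of the cubic is invariant by itself.
In agreement with Theorem~\ref{P3_thm}, we obtain $W_{0,3}^6=-2$ and $W_{1,3}^6=0$.
\end{eg}

\end{document}
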